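\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Weak Hessian Schemes of Arbitrary Order for Fully Nonlinear Elliptic Equations on Polytopal Meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A discretization of arbitrary order is constructed for fully nonlinear uniformly elliptic equations, including Isaacs equations. The operator need not be convex or differentiable, and no Cordes condition is imposed. On each cell of a polytopal mesh, derivatives are replaced by polynomial weak derivatives, and a stabilizer is added inside the nonlinearity. The stencil size is bounded independently of the mesh size $h$. Although the scheme is not monotone, it has exactly one solution and is uniformly stable in the maximum norm. For every $k\ge2$, its error is $O(h^{k-1})$ when the exact solution is of class $C^{k+1}$. Without any smoothness of the solution, it converges uniformly to the viscosity solution whenever the equation obeys a comparison principle.
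\end{abstract}

\section{Introduction}

We study the approximation of a function $u$ that solves
\begin{align}
F(x,u,\nabla u,\nabla^2u)&=0\quad\text{in }\Omega,\label{pde}\\
u&=g\quad\text{on }\partial\Omega,\label{bc}
\end{align}
where $\Omega\subset\R^d$, $d\ge2$, is a bounded Lipschitz domain, $g$ is continuous, and $F$ is uniformly elliptic. The main example is the Isaacs operator of stochastic differential games,
\begin{equation}\label{isaacs}
F(x,r,p,M)=\inf_i\sup_j\big(A^{ij}(x):M+b^{ij}(x)\cdot p-c^{ij}(x)r-f^{ij}(x)\big).
\end{equation}

Solutions of (\ref{pde}) can fail to be twice differentiable \cite{nv} and are understood in the viscosity sense \cite{cil}. The standard route to convergence is therefore the theorem of Barles and Souganidis \cite{bs}, which requires a monotone scheme. Such schemes exist for all uniformly elliptic operators \cite{mw,kt92}, and algebraic rates are known for them \cite{cs,krylov,turanova,sz}. However, their order of consistency cannot exceed two \cite{oberman}. It has been a long-standing problem to obtain high order while keeping unique solvability, stability, and convergence to viscosity solutions; see the surveys \cite{fgn,nsz}.

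Several approaches achieve part of this. Smears and S\"uli \cite{ss} for Bellman equations, and Kawecki and Smears \cite{ks} for Isaacs equations, obtained well-posed methods of any order under the Cordes condition. For $d\ge3$ this condition restricts the anisotropy of the coefficients. B\"ohmer \cite{bohmer} treated differentiable operators in a neighborhood of a smooth solution. Filtered schemes \cite{fo,bpr} converge because they stay close to a monotone scheme, but that argument gives neither uniqueness nor a global high order error bound. Feng and Lewis \cite{fl} analyzed a non-monotone scheme of low order for Bellman equations. Gallistl and Tran \cite{gt} proved maximum norm convergence, under structural assumptions on $F$, for global minimizers of a residual; this minimization problem is in general not convex. For linear equations, there are weak Galerkin methods in non-divergence form \cite{ww,wz}, and classical stable high order differences for the Laplacian \cite{bh}.

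This paper solves the problem for uniformly elliptic operators. For any prescribed order we give one scheme that is uniquely solvable, stable in the maximum norm, accurate to that order on smooth solutions, and convergent to nonsmooth viscosity solutions. To our knowledge, no earlier scheme of order above two was known to have these properties for the whole class (\ref{isaacs}).

The definition of the weak derivatives follows the weak Galerkin treatment of the biharmonic equation by Mu, Wang and Ye \cite{mwy}, which builds on \cite{wy}. There, a second order operator is applied to nonsmooth functions by duality against polynomials on each polytopal cell. The resulting operator commutes with a projection, and a stabilizer controls what the polynomials do not detect. We apply this duality to functions given on a lattice that is finer than the mesh by a fixed factor. Schematically, the equation at a lattice node is
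\begin{equation}\label{formal}
F\big(x,u_h,\nabla_wu_h,\nabla_w^2u_h+\mathcal S(u_h)\big)=0,
\end{equation}
where the stabilizer $\mathcal S$ vanishes on polynomials of degree $k$. As in defect correction \cite{stetter}, the result is a monotone scheme plus a correction. The correction has size $\theta h^{-2}$ in the maximum norm, with $\theta$ small but fixed, so a Neumann series argument does not apply. The main new step shows that it is nevertheless harmless at the points where a maximum principle is used. For this we apply a Harnack inequality at a contact point, a device familiar from the regularity theory of obstacle problems \cite{caff}.

Section \ref{s:prelim} fixes the assumptions. The weak derivatives are defined in Section \ref{s:weak}, and the scheme in Section \ref{s:scheme}. Section \ref{s:proj} treats projections and consistency. Stability and unique solvability are proved in Section \ref{s:stab}, the error estimate in Section \ref{s:error}, and convergence to viscosity solutions in Section \ref{s:visc}. Section \ref{s:rem} describes the scope of the results. Three auxiliary lemmas are proved in the appendix.

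\section{Preliminaries and Notation}\label{s:prelim}

We write $B(x,r)$ and $\bar B(x,r)$ for open and closed balls, $\rho(x)$ for the distance from $x$ to $\partial\Omega$, and $\partial_y=y\cdot\nabla$ for $y\in\R^d$. The symbol $\|\cdot\|_D$ denotes the maximum norm on a set $D$, and $P_n$ the polynomials of degree at most $n$. The space $C^s(\bar\Omega)$ consists of the restrictions of functions in $C^s(\R^d)$, a H\"older space if $s$ is not an integer, with the quotient norm.

The function $F$ is continuous on $\bar\Omega\times\R\times\R^d\times\R^{d\times d}_{\rm sym}$. We assume that, for some $0<\lambda\le\Lambda$ and all arguments,
\begin{align}
F(x,r,p,M)-F(x,r,p,M')&\le\max_{\lambda I\le A\le\Lambda I}A:(M-M'),\label{F1}\\
|F(x,r,p,M)-F(x,r',p',M)|&\le\Lambda\big(|r-r'|+|p-p'|\big),\label{F2}
\end{align}
and that $F$ is nonincreasing in $r$.

An upper semicontinuous function $v$ is a \emph{subsolution} if $F(x,v(x),\nabla\varphi(x),\nabla^2\varphi(x))\ge0$ whenever $\varphi$ is smooth and $v-\varphi$ has a strict local maximum at $x\in\Omega$. Supersolutions are defined symmetrically. The \emph{comparison principle} holds if a subsolution and a supersolution, semicontinuous on $\bar\Omega$ and ordered on $\partial\Omega$, are always ordered in $\Omega$. This is the case for (\ref{isaacs}) with uniformly Lipschitz coefficients \cite{il}. We assume it only in Section \ref{s:visc}.

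The next lemma expresses $F$ through finitely many directional derivatives. It goes back to \cite{mw,kt92}, and a proof is given in the appendix.

\begin{lemma}\label{l:rep}
There are a finite set $Y\subset\Z^d\setminus\{0\}$ containing $e_1,\dots,e_d$ and numbers $0<\lambda_0\le\Lambda_0$, depending only on $d,\lambda,\Lambda$, for which there is a function $\F(x,r,p,\xi)$, $\xi\in\R^Y$, with the following properties. First,
\begin{equation}\label{rep1}
\F\big(x,r,p,(y\cdot My)_{y\in Y}\big)=F(x,r,p,M).
\end{equation}
Second, every difference of values of $\F$ at one point $x$ can be written as
\begin{equation}\label{rep2}
\F(x,r,p,\xi)-\F(x,r',p',\xi')=\sum_{y\in Y}a_y(\xi_y-\xi_y')+b\cdot(p-p')-c(r-r')
\end{equation}
with coefficients that satisfy
\begin{equation}\label{coef}
\lambda_0\le a_y\le\Lambda_0,\qquad |b|\le\Lambda,\qquad 0\le c\le\Lambda.
\end{equation}
\end{lemma}

Let $\T_h$ be a partition of $\Omega$ into disjoint cells. We require only that each cell $T$ has diameter at most $h$ and contains a ball $B_T=B(x_T,\gamma h)$, where $\gamma>0$ is fixed. Cells may be polytopes with any number of faces, or may be curved. Fix an integer $k\ge2$ and a parameter $\theta>0$, and put
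\[
\eps=\theta h,\qquad\sigma=\theta+h.
\]
A constant is \emph{universal} if it depends only on $d,k,\lambda,\Lambda,\gamma$ and $\Omega$, and $C$ denotes such a constant. \emph{All statements below are made for $\theta\le\theta_0$ and $h\le h_0$}, where $\theta_0$ and $h_0$ are positive universal constants. They will be decreased finitely many times. To begin with, we require $\eps|y|<\gamma h/4$ for $y\in Y$, and $\eps\sqrt d\le h/4$.

\section{Discrete Weak Gradient and Discrete Weak Hessian}\label{s:weak}

Let $X_0=\eps\Z^d\cap\Omega$ be the set of interior nodes. For $x\in X_0$ and $y\in Y$, let $\eps_\pm$ be the smallest $t\in(0,\eps]$ with $x\pm ty\in\partial\Omega$, and let $\eps_\pm=\eps$ if there is none. Those points $x\pm\eps_\pm y$ that lie on $\partial\Omega$ form the set $X_b$; the others belong to $X_0$. Put $X=X_0\cup X_b$ and let $V_h$ be the space of real functions on $X$. A function on $\bar\Omega$ is identified with its restriction to $X$.

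For $v\in V_h$ and $x\in X_0$, define the Shortley--Weller differences
\begin{align*}
\delta^1_yv(x)&=\frac{v(x+\eps_+y)-v(x-\eps_-y)}{\eps_++\eps_-},\\
\delta^2_yv(x)&=\frac2{\eps_++\eps_-}\Big(\frac{v(x+\eps_+y)-v(x)}{\eps_+}+\frac{v(x-\eps_-y)-v(x)}{\eps_-}\Big).
\end{align*}
By Taylor's formula,
\begin{equation}\label{J}
\delta_y^j\varphi(x)=J^j_y(\partial_y^j\varphi)(x),\qquad \varphi\in C^j,\quad j=1,2,
\end{equation}
where $J^j_yf(x)$ is the mean of $f$ with respect to a probability measure on the segment from $x-\eps_-y$ to $x+\eps_+y$. This measure is uniform for $j=1$ and has a hat-shaped density for $j=2$. In particular,
\begin{equation}\label{Jbound}
|J_y^jf(x)|\le\|f\|_{\bar B(x,h)},\qquad |J^j_yf(x)-f(x)|\le C\eps\|\nabla f\|_{\bar B(x,h)}.
\end{equation}

Let $\ip vw=\theta^d\sum_{x\in X_0}v(x)w(x)$. For each cell choose a smooth function $0\le\eta_T\le1$ that equals one on $B(x_T,\gamma h/4)$, vanishes outside $B(x_T,\gamma h/2)$, and satisfies $|\nabla^j\eta_T|\le Ch^{-j}$ for $j=1,2$. As in \cite{mwy}, we define derivatives by moving them onto test functions built from polynomials.

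\begin{defi}
For $v\in V_h$, $T\in\T_h$, $y\in Y$ and $j=1,2$, the discrete weak derivative $\partial^j_{w,y}v$ on $T$ is the polynomial in $P_{k-2}$ such that
\begin{equation}\label{weak}
\ip{J_y^j\,\partial^j_{w,y}v}{\eta_T\phi}=(-1)^j\ip{v}{\delta^j_y(\eta_T\phi)}\qquad\text{for all }\phi\in P_{k-2}.
\end{equation}
The discrete weak gradient is $\nabla_wv=(\partial^1_{w,e_i}v)_{i=1}^d$, and the discrete weak Hessian is the family $(\partial^2_{w,y}v)_{y\in Y}$.
\end{defi}

In any formula at a node $x\in T$, we use the polynomial belonging to $T$, extended to $\R^d$. For polynomials we abbreviate $\|\phi\|_*=\|\phi\|_{\bar B(x_T,2h)}$. Note that $B_T\subset\bar B(x,h)\subset\bar B(x_T,2h)$ for $x\in T$.

\begin{lemma}\label{l:weak}
For all $\phi\in P_{k-2}$,
\begin{equation}\label{coercive}
\|\phi\|_*^2\le C\ip{J_y^j\phi}{\eta_T\phi}.
\end{equation}
Hence (\ref{weak}) has a unique solution, and
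\begin{equation}\label{weakbound}
\|\partial^j_{w,y}v\|_*\le Ch^{-j}\|v\|_{X\cap B_T}.
\end{equation}
\end{lemma}

\begin{proof}
Scaling and the equivalence of norms on $P_{k-2}$ give
\begin{equation}\label{inverse}
\|\phi\|_*+h\|\nabla\phi\|_*+h^2\|\nabla^2\phi\|_*\le C\|\phi\|_{B(x_T,\gamma h/8)}.
\end{equation}
Thus $|\phi|\ge\|\phi\|_*/C$ on some ball of radius $h/C$ inside $B(x_T,\gamma h/4)$. For small $\theta$ this ball contains at least $\theta^{-d}/C$ nodes, so $\ip\phi{\eta_T\phi}\ge\|\phi\|_*^2/C$. The ball $B_T$ contains at most $C\theta^{-d}$ nodes. Therefore (\ref{Jbound}) and (\ref{inverse}) give $|\ip{J^j_y\phi-\phi}{\eta_T\phi}|\le C\theta\|\phi\|_*^2$, and (\ref{coercive}) follows for small $\theta$.

The function $\delta_y^j(\eta_T\phi)$ vanishes outside $B(x_T,3\gamma h/4)$. By (\ref{J}) and (\ref{inverse}), it is bounded by $Ch^{-j}\|\phi\|_*$. Taking $\phi=\partial^j_{w,y}v$ in (\ref{weak}) now proves (\ref{weakbound}).
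\end{proof}

\section{The Stabilized Scheme}\label{s:scheme}

The stabilizer is the part of a second difference that the weak derivative does not explain:
\[
\mathcal S_yv(x)=\delta_y^2v(x)-J_y^2(\partial^2_{w,y}v)(x),\qquad x\in X_0.
\]
We set
\[
H_yv=\partial^2_{w,y}v+\mathcal S_yv,\qquad
F_h[v](x)=\F\big(x,v(x),\nabla_wv(x),(H_yv(x))_{y\in Y}\big).
\]

\begin{algorithm}
Find $u_h\in V_h$ such that
\begin{equation}\label{scheme}
F_h[u_h]=0\quad\text{on }X_0,\qquad u_h=g\quad\text{on }X_b.
\end{equation}
\end{algorithm}

The equation at $x\in T$ involves only $x$, its $2|Y|$ neighbors, and the nodes in $B_T$. For fixed $\theta$ there are $O(h^{-d})$ equations, each with a bounded number of unknowns.

The analysis reduces to a class of linear operators. We call $\LL$ \emph{admissible} if
\begin{equation}\label{LL}
\LL v=\sum_{y\in Y}a_yH_yv+b\cdot\nabla_wv-cv\quad\text{on }X_0,
\end{equation}
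where $a_y,b,c$ are arbitrary functions on $X_0$ satisfying (\ref{coef}). By (\ref{rep2}), for any $v,v'\in V_h$ there is an admissible $\LL$ with
\begin{equation}\label{lin}
F_h[v]-F_h[v']=\LL(v-v').
\end{equation}

\begin{lemma}\label{l:split}
Every admissible operator has the form $\LL=L+R$, where $Lv=\sum_ya_y\delta_y^2v$ and
\begin{equation}\label{R}
|Rv(x)|\le C_0\,\sigma h^{-2}\|v\|_{X\cap\bar B(x,h)},\qquad x\in X_0,
\end{equation}
with a universal constant $C_0$.
\end{lemma}

\begin{proof}
We have $Rv=\sum_ya_y(I-J_y^2)\partial^2_{w,y}v+b\cdot\nabla_wv-cv$. By (\ref{Jbound}), (\ref{inverse}) and (\ref{weakbound}), the three terms are bounded by $C\eps h^{-3}$, $Ch^{-1}$ and $C$, respectively, times $\|v\|_{X\cap\bar B(x,h)}$.
\end{proof}

Unique solvability of (\ref{scheme}) will be a consequence of stability; see Theorem \ref{t:exist}.

\section{Projections and Approximation Properties}\label{s:proj}

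For a continuous function $f$ on $B_T$, define $Q^j_yf\in P_{k-2}$ by
\[
\ip{J_y^jQ_y^jf}{\eta_T\phi}=\ip{J_y^jf}{\eta_T\phi}\qquad\text{for all }\phi\in P_{k-2}.
\]
By (\ref{coercive}), $Q_y^j$ is a projection onto $P_{k-2}$, and
\begin{equation}\label{Q}
\|Q_y^jf\|_*\le C\|f\|_{B_T}.
\end{equation}
The following identity is the counterpart of the commuting property of the weak Laplacian in \cite{mwy}.

\begin{lemma}\label{l:commute}
If $\varphi\in C^j(B_T)$, then $\partial^j_{w,y}\varphi=Q^j_y(\partial_y^j\varphi)$ on $T$.
\end{lemma}

\begin{proof}
At the nodes of $B(x_T,3\gamma h/4)$ we have $\eps_\pm=\eps$. Summation by parts and (\ref{J}) therefore give
\[
(-1)^j\ip\varphi{\delta_y^j(\eta_T\phi)}=\ip{\delta^j_y\varphi}{\eta_T\phi}=\ip{J_y^j\partial_y^j\varphi}{\eta_T\phi}.
\]
Comparison with (\ref{weak}) proves the claim.
\end{proof}

\begin{lemma}\label{l:cons}
Let $x\in X_0$ and $D=\bar B(x,h)$. If $\varphi\in C^s(D)$ with $2<s\le k+1$, then
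\begin{equation}\label{cons1}
|H_y\varphi(x)-\partial_y^2\varphi(x)|+|\nabla_w\varphi(x)-\nabla\varphi(x)|\le Ch^{s-2}\|\varphi\|_{C^s(D)}.
\end{equation}
If $\varphi\in C^3(D)$, then
\begin{equation}\label{cons2}
|H_y\varphi(x)-\partial_y^2\varphi(x)|\le C\eps\|\nabla^3\varphi\|_D,\qquad
|\nabla_w\varphi(x)-\nabla\varphi(x)|\le Ch\|\nabla^2\varphi\|_D.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=\partial_y^2\varphi$. By Lemma \ref{l:commute} and (\ref{J}),
\begin{equation}\label{identity}
H_y\varphi-\partial_y^2\varphi=(J_y^2-I)(f-Q_y^2f).
\end{equation}
By (\ref{Q}) and Taylor's theorem,
\[
\|f-Q_y^2f\|_D\le C\inf_{\phi\in P_{k-2}}\|f-\phi\|_D\le Ch^{s-2}\|\varphi\|_{C^s(D)}.
\]
With the first inequality in (\ref{Jbound}), this bounds the first term of (\ref{cons1}). Next, (\ref{inverse}) and (\ref{Q}), applied to $f-f(x)$, give $\|\nabla Q_y^2f\|_D\le C\|\nabla f\|_D$. Now (\ref{identity}) and the second inequality in (\ref{Jbound}) yield the first part of (\ref{cons2}).

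Finally, the components of $\nabla\varphi-\nabla_w\varphi$ are $(I-Q^1_{e_i})\partial_{e_i}\varphi$. Both gradient bounds follow from (\ref{Q}) and Taylor's theorem.
\end{proof}

\section{Stability in the Maximum Norm}\label{s:stab}

Throughout this section $\LL=L+R$ is admissible. If $v\ge0$ vanishes at a node $x_0$, then $Lv(x_0)\ge0$. We shall show that $\LL$ nearly shares this property. The tool is the following Harnack inequality for $L$, which is derived in the appendix from \cite{kt90,lawler}.

\begin{lemma}\label{l:harnack}
There is a universal $C_H$ with the following property. If $x_1\in X_0$, $\bar B(x_1,4h)\subset\Omega$, and $v\ge0$ on $X\cap\bar B(x_1,4h)$, then
\[
v(x_1)\le C_H\big(v(x_2)+h^2\|Lv\|_{X\cap B(x_1,3h)}\big)\qquad\text{for all }x_2\in X\cap\bar B(x_1,h).
\]
\end{lemma}

\subsection{An Estimate at Contact Points}

\begin{lemma}\label{l:contact}
Let $x_0\in X_0$, $0<\ell\le\rho(x_0)$, and $\N=X\cap\bar B(x_0,\ell+h)$. If $v\ge0$ on $\N$ and $v(x_0)=0$, then
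\begin{equation}\label{contact}
\LL v(x_0)\ge-C\sigma\big(\Gamma+h^{-2}e^{-\ell/h}\|v\|_\N\big),
\end{equation}
where
\[
\Gamma=\max_{x\in X_0\cap B(x_0,\ell)}e^{-|x-x_0|/h}|\LL v(x)|.
\]
\end{lemma}

\begin{proof}
Fix a universal $\mu\ge1$ with $C_He^{-\mu/2}\le1/4$. We may assume that $C_HC_0e^{4\mu}\sigma\le1/4$. Let
\[
W=\max_{x\in\N}e^{-\mu|x-x_0|/h}v(x).
\]
Since $Lv(x_0)\ge0$, Lemma \ref{l:split} gives $\LL v(x_0)\ge-C_0e^\mu\sigma h^{-2}W$. It therefore suffices to prove
\begin{equation}\label{W}
W\le C\big(h^2\Gamma+e^{-\ell/h}\|v\|_\N\big).
\end{equation}

Let $W$ be attained at $x_1$, and put $t=|x_1-x_0|$. If $t>\ell-5h$, then $W\le e^5e^{-\ell/h}\|v\|_\N$, and (\ref{W}) holds. Suppose that $t\le\ell-5h$. Then $\bar B(x_1,4h)\subset B(x_0,\ell)\subset\Omega$.

If $t\le h$, set $x_2=x_0$. Otherwise consider the point of the segment $[x_1,x_0]$ at distance $3h/4$ from $x_1$, and let $x_2$ be a node within distance $h/4$ of it. Then $|x_2-x_0|\le t-h/2$. In both cases,
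\[
|x_2-x_1|\le h,\qquad v(x_2)\le e^{-\mu/2}e^{\mu t/h}W.
\]
For a node $x\in B(x_1,3h)$, the definitions of $\Gamma$ and $W$, together with (\ref{R}), give
\[
|Lv(x)|\le|\LL v(x)|+|Rv(x)|\le e^{\mu t/h}\big(e^3\Gamma+C_0e^{4\mu}\sigma h^{-2}W\big).
\]
Insert these bounds in Lemma \ref{l:harnack} and divide by $e^{\mu t/h}$. The result is
\[
W\le C_H\big(e^{-\mu/2}W+e^3h^2\Gamma+C_0e^{4\mu}\sigma W\big)\le\tfrac12W+C_He^3h^2\Gamma,
\]
which proves (\ref{W}).
\end{proof}

\subsection{Contact Points near the Boundary}

The last term in (\ref{contact}) is large when $\rho(x_0)$ is comparable to $h$. We compensate for it with bounded barriers whose second derivatives are of order $h^{-2}$ near the boundary. They are constructed in the appendix.

\begin{lemma}\label{l:barrier}
There are universal constants $\alpha,t_0,R_0\in(0,1]$, with $t_0\le R_0/4$, and $0<c_1\le1\le C_1$, as well as continuous functions $\psi$ and $w_{z,t}$ on $\bar\Omega$, for $z\in\partial\Omega$ and $0<t\le t_0$, with the following properties. The functions do not depend on $h$, $\theta$ or $\LL$, and
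\begin{gather}
0\le\psi\le C_1,\qquad-C_1\le\LL\psi\le-1,\label{psi}\\
0\le w_{z,t}(x)\le C_1\Big(\frac t{|x-z|+t}\Big)^\alpha,\label{wup}\\
w_{z,t}(x)\ge c_1\Big(\frac t{|x-z|+t}\Big)^\alpha\quad\text{if }|x-z|\le R_0/2.\label{wlow}
\end{gather}
If $h\le t$, then on $X_0$
\begin{equation}\label{Lw}
c_1\omega_{z,t}-C_1\le\LL w_{z,t}\le C_1(\omega_{z,t}+1),\qquad\omega_{z,t}(x)=\frac{t^\alpha}{(|x-z|+t)^{\alpha+2}}.
\end{equation}
\end{lemma}

Assume $h\le t_0$. Choose a finite set $Z\subset\partial\Omega$ such that every boundary point is within distance $h$ of $Z$, and put
\[
\bar w=\max_{z\in Z}w_{z,h},\qquad\text{so that}\quad0\le\bar w\le C_1.
\]

\begin{lemma}\label{l:nomax}
Let $0<\kappa\le1$ and $K\ge1$. There is $\sigma_1>0$, depending only on $\kappa$, $K$ and universal constants, such that the following holds for $\sigma\le\sigma_1$. Let $x_0\in X_0$ and $\N=X\cap\bar B(x_0,\rho(x_0)+h)$. Suppose that, for some $E\ge(C_1+1)\kappa$,
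\[
|V|\le K\quad\text{on }\N,\qquad E\le\LL V\le KE\quad\text{on }\N\cap X_0.
\]
Then $V+\kappa\bar w$ does not attain a nonnegative maximum over $\N$ at $x_0$.
\end{lemma}

\begin{proof}
Suppose that it does, and let $m\in[0,K+C_1]$ be the maximum. Choose $z\in Z$ with $w_{z,h}(x_0)=\bar w(x_0)$, and write $\rho_0=\rho(x_0)$ and $\omega_0=\omega_{z,h}(x_0)$. The function
\[
v=m-V-\kappa w_{z,h}
\]
satisfies $0\le v\le2K+C_1$ on $\N$ and $v(x_0)=0$. Since $\LL1=-c\le0$, (\ref{Lw}) gives
\begin{equation}\label{upper}
\LL v(x_0)\le-E-\kappa(c_1\omega_0-C_1)\le-\frac E{C_1+1}-c_1\kappa\omega_0.
\end{equation}

We now apply Lemma \ref{l:contact} with $\ell=\rho_0$. From
\[
\omega_{z,h}(x)\le(1+|x-x_0|/h)^{\alpha+2}\omega_0
\]
and (\ref{Lw}) we obtain $\Gamma\le CK(E+1+\omega_0)$. We claim that
\begin{equation}\label{tail}
h^{-2}e^{-\rho_0/h}\le C(1+\omega_0).
\end{equation}
If $\rho_0\ge R_0/4$, the left side is bounded by a universal constant. Otherwise there is $z_1\in Z$ with $|x_0-z_1|\le\rho_0+h\le R_0/2$. Since $w_{z_1,h}(x_0)\le w_{z,h}(x_0)$, (\ref{wup}) and (\ref{wlow}) imply $|x_0-z|+h\le C(\rho_0+h)$. Hence $C\omega_0\ge h^{-2}(1+\rho_0/h)^{-\alpha-2}$, which gives (\ref{tail}).

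Using (\ref{contact}), (\ref{tail}) and $1\le E/\kappa$, we find
\[
\LL v(x_0)\ge-CK\sigma(E+1+\omega_0)\ge-CK\kappa^{-1}\sigma(E+\kappa\omega_0).
\]
This contradicts (\ref{upper}) when $\sigma$ is smaller than a universal multiple of $\kappa/K$.
\end{proof}

The lemma will be used for two universal pairs $(\kappa,K)$. We take $\theta_0+h_0$ below both values of $\sigma_1$.

\subsection{Stability and Unique Solvability}

\begin{theorem}\label{t:stab}
Every admissible $\LL$ satisfies
\begin{equation}\label{stablin}
\|v\|_X\le C\big(\|\LL v\|_{X_0}+\|v\|_{X_b}\big),\qquad v\in V_h.
\end{equation}
Consequently, for all $v,v'\in V_h$,
\begin{equation}\label{stab}
\|v-v'\|_X\le C\big(\|F_h[v]-F_h[v']\|_{X_0}+\|v-v'\|_{X_b}\big).
\end{equation}
\end{theorem}

\begin{proof}
By scaling and a change of sign, assume that $\|v\|_X=\max_Xv=1$. Put $K=C_1+1$ and $\kappa=1/(4K^2)$. It suffices to exclude the possibility that both $\|\LL v\|_{X_0}\le\kappa$ and $\|v\|_{X_b}\le\kappa$.

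Assume these two bounds, and set $V=v-(C_1+2)\kappa\psi$ and $E=K\kappa$. Since $C_1(C_1+2)+1=K^2$, (\ref{psi}) gives
\[
E\le\LL V\le KE\quad\text{on }X_0,\qquad v-\tfrac14\le V\le v\quad\text{on }X.
\]
In particular $|V|\le K$. The maximum of $V+\kappa\bar w$ over $X$ is at least $3/4$, while its values on $X_b$ are at most $K\kappa\le1/4$. The maximum is therefore attained in $X_0$, contrary to Lemma \ref{l:nomax}. This proves (\ref{stablin}), and (\ref{stab}) follows from (\ref{lin}).
\end{proof}

\begin{theorem}\label{t:exist}
The scheme (\ref{scheme}) has exactly one solution, and
\begin{equation}\label{bound}
\|u_h\|_X\le C\big(\|F(\cdot,0,0,0)\|_{\bar\Omega}+\|g\|_{\partial\Omega}\big).
\end{equation}
\end{theorem}

\begin{proof}
Fix $v=g$ on $X_b$, and regard $v\mapsto F_h[v]$ as a map from $\R^{X_0}$ to itself. It is continuous by (\ref{rep2}). By (\ref{stab}), it is injective and has closed range. Its range is open by invariance of domain. Hence it is a homeomorphism onto $\R^{X_0}$. The bound (\ref{bound}) is (\ref{stab}) with $v=u_h$ and $v'=0$.
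\end{proof}

\section{An Error Estimate in the Maximum Norm}\label{s:error}

We first record the equation satisfied by the error.

\begin{lemma}\label{l:erreq}
Let $u\in C^s(\bar\Omega)$, $2<s\le k+1$, solve (\ref{pde})--(\ref{bc}), and let $e_h=u-u_h\in V_h$. Then $e_h=0$ on $X_b$, and there is an admissible $\LL$ such that
\[
\LL e_h=F_h[u],\qquad\|F_h[u]\|_{X_0}\le Ch^{s-2}\|u\|_{C^s(\bar\Omega)}.
\]
\end{lemma}

\begin{proof}
The equation follows from (\ref{lin}) and (\ref{scheme}). By (\ref{rep1}) and (\ref{pde}), we have $\F(x,u,\nabla u,(\partial_y^2u)_y)=0$. Subtract this from $F_h[u](x)$, use (\ref{rep2}), and apply (\ref{cons1}) to an extension of $u$.
\end{proof}

\begin{theorem}\label{t:error}
If (\ref{pde})--(\ref{bc}) has a solution $u\in C^s(\bar\Omega)$ with $2<s\le k+1$, then
\[
\|u-u_h\|_X\le Ch^{s-2}\|u\|_{C^s(\bar\Omega)}.
\]
In particular, the order of convergence is $k-1$ for $u\in C^{k+1}(\bar\Omega)$.
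\end{theorem}

\begin{proof}
Apply (\ref{stablin}) to the equation in Lemma \ref{l:erreq}.
\end{proof}

The constant does not involve any derivative or modulus of continuity of $F$ beyond (\ref{F1}) and (\ref{F2}). Thus the order is not reduced where the optimal controls in (\ref{isaacs}) switch, as long as $u$ itself is smooth.

\section{Convergence to Viscosity Solutions}\label{s:visc}

We now drop all smoothness assumptions on the solution. Consider any sequence of partitions with $h\to0$, with $\gamma$ and $\theta\le\theta_0$ fixed. Following \cite{bs}, define for $x\in\bar\Omega$
\[
u^*(x)=\limsup_{h\to0,\ X\ni x_h\to x}u_h(x_h),\qquad u_*(x)=\liminf_{h\to0,\ X\ni x_h\to x}u_h(x_h).
\]
Every cell contains nodes, so these functions are well defined. They are bounded by (\ref{bound}), they are upper and lower semicontinuous, respectively, and $u_*\le u^*$. Lemmas \ref{l:contact} and \ref{l:nomax} will take the place of monotonicity in the argument of \cite{bs}.

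\begin{lemma}\label{l:interior}
The function $u^*$ is a subsolution of (\ref{pde}), and $u_*$ is a supersolution.
\end{lemma}

\begin{proof}
Let $u^*-\varphi$ have a strict local maximum at $\bar x\in\Omega$, where $\varphi$ is smooth and $\varphi(\bar x)=u^*(\bar x)$. Suppose that
\[
F(\bar x,\varphi(\bar x),\nabla\varphi(\bar x),\nabla^2\varphi(\bar x))=-E<0.
\]
Choose $\ell>0$ so that $D=\bar B(\bar x,2\ell)\subset\Omega$, the maximum is strict on $D$, and $F(x,\varphi,\nabla\varphi,\nabla^2\varphi)$ differs from $-E$ by at most $E/4$ on $D$. Let $m_h$ be the maximum of $u_h-\varphi$ over $X\cap D$, attained at $x_h$. By the definition of $u^*$, there is a subsequence along which $x_h\to\bar x$ and $m_h\to0$.

The function $v=\varphi+m_h-u_h$ is nonnegative on $X\cap D$, vanishes at $x_h$, and is bounded on $X\cap D$ uniformly in $h$. By (\ref{lin}), there is an admissible $\LL$ with $\LL v=F_h[\varphi+m_h]$. By (\ref{rep1}), (\ref{rep2}) and (\ref{cons1}), we have
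\[
-2E\le\LL v\le-E/2\quad\text{on }X\cap D
\]
for small $h$. Lemma \ref{l:contact}, applied at $x_h$ with radius $\ell$, now gives
\[
E/2\le C\sigma\big(2E+o(1)\big).
\]
The constant $C$ is universal, so we may require $C(\theta_0+h_0)\le1/8$. This is a contradiction for small $h$.

For $u_*$ the same argument applies with $v=u_h-\varphi-m_h$, where $m_h$ is now the minimum of $u_h-\varphi$.
\end{proof}

\begin{lemma}\label{l:boundary}
We have $u^*=u_*=g$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Fix $z\in\partial\Omega$ and put $G=\max\{u^*(z)-g(z),\,g(z)-u_*(z)\}$. Then $G\ge0$, and we must show that $G=0$. Suppose that $G>0$. Define $v=\pm(u_h-g(z))/G$, choosing the sign so that $v(x_h)\to1$ along a subsequence for some nodes $x_h\to z$. By (\ref{lin}), applied to $u_h$ and the constant $g(z)$, there is an admissible $\LL$ with
\[
\|\LL v\|_{X_0}\le M:=\|F(\cdot,g(z),0,0)\|_{\bar\Omega}/G.
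\]

Let $\beta=c_1/(16C_1)$ and $\kappa=\beta/C_1$. By the definition of $G$ and the continuity of $g$, there is $r>0$ such that, for all small $h$,
\[
|v|\le1+\beta\quad\text{on }X\cap\bar B(z,r),\qquad|v|\le\tfrac14\quad\text{on }X_b\cap\bar B(z,r).
\]
For $t\in(0,t_0]$, to be fixed independently of $h$, put $V=v+w_{z,t}/(4C_1)$. Let $x_0$ maximize $V+\kappa\bar w$ over $X\cap\bar B(z,r)$.

By (\ref{wlow}), $w_{z,t}(z)/(4C_1)\ge4\beta$. Evaluating at $x_h$, we see that the maximum is at least $1+3\beta$ for small $h$ in the subsequence. At boundary nodes of the ball, $V+\kappa\bar w\le\frac14+\frac14+\beta<1$. Hence $x_0\in X_0$. Moreover,
\[
\frac{w_{z,t}(x_0)}{4C_1}\ge(1+3\beta)-(1+\beta)-\beta=\beta.
\]
By (\ref{wup}), this implies $|x_0-z|\le C_2t$, where $C_2=(4\beta)^{-1/\alpha}$ is universal. For $h\le t$, the set $\N$ of Lemma \ref{l:nomax} therefore lies in $\bar B(z,(2C_2+1)t)$. On that ball, $t^{-2}/C\le\omega_{z,t}\le t^{-2}$. Thus (\ref{Lw}) gives, with a universal $C_3\ge1$,
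\[
t^{-2}/C_3-C_3-M\le\LL V\le C_3t^{-2}+C_3+M\quad\text{on }\N\cap X_0.
\]

Put $E=t^{-2}/(2C_3)$ and $K=4C_3^2$. Fix $t$ so small that $(2C_2+1)t\le r$, $E\ge C_3+M$, and $E\ge(C_1+1)\kappa$. Then $E\le\LL V\le KE$ on $\N\cap X_0$, and $|V|\le2\le K$ on $\N$. Since $V+\kappa\bar w$ has a positive maximum over $\N$ at $x_0$, this contradicts Lemma \ref{l:nomax} for the universal pair $(\kappa,K)$.
\end{proof}

\begin{theorem}\label{t:visc}
Assume that (\ref{pde}) obeys the comparison principle. Then (\ref{pde})--(\ref{bc}) has a unique viscosity solution $u\in C(\bar\Omega)$, and for every $k\ge2$ and every fixed $\theta\le\theta_0$,
\[
\lim_{h\to0}\|u-u_h\|_X=0.
\]
\end{theorem}

\begin{proof}
Lemmas \ref{l:interior} and \ref{l:boundary} and the comparison principle give $u^*\le u_*$. Hence $u:=u^*=u_*$ is a continuous viscosity solution, and it is unique by comparison. If the convergence were not uniform, there would be a subsequence and nodes $x_h\to x\in\bar\Omega$ with $|u_h(x_h)-u(x_h)|$ bounded away from zero. This contradicts $u^*(x)=u_*(x)=u(x)$.
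\end{proof}

\section{Concluding Remarks}\label{s:rem}

For $k\ge4$ the scheme is not monotone, even for the Laplacian. To see this, take $\F=\sum_ya_y\xi_y$ with $\sum_ya_yy\otimes y=I$. By (\ref{identity}), $F_h[\varphi]=\Delta\varphi$ for $\varphi\in P_k$. If the equation at $x_0$ had nonnegative off-diagonal coefficients, the choice $\varphi=|x-x_0|^4$ would force all of them to vanish. The choice $\varphi=|x-x_0|^2$ would then give $0=2d$.

Two facts are relevant for solving (\ref{scheme}). By (\ref{stab}), the residual of any iterate bounds its distance from $u_h$. Also, since the residual map is a homeomorphism, its norm has no local minimum other than $u_h$.

The results have the following limits. Uniform ellipticity is essential to the proof, so degenerate equations are not covered. No rate is claimed for solutions that do not belong to $C^s(\bar\Omega)$ for some $s>2$. The threshold $\theta_0$ depends on a Harnack constant, and the value given by the proof is likely to be very small. We have not carried out numerical experiments to find practical values.

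\appendix
\section{Appendix}

\subsection{Representation by Directional Derivatives}

\begin{proof}[Proof of Lemma \ref{l:rep}]
The finite nonnegative combinations of the matrices $y\otimes y$, $y\in\Z^d$, form a convex cone that is dense in the positive semidefinite cone. It therefore contains every positive definite matrix. Each such matrix is interior to a simplex with positive definite vertices. By compactness, one finite set $Y$ generates all matrices $B$ with $\frac\lambda2I\le B\le\Lambda I$. Add the vectors $e_i$ to $Y$, and put
\[
\lambda_0=\frac\lambda{2\sum_{y\in Y}|y|^2},\qquad\Lambda_0=d\Lambda.
\]
Let $\lambda I\le A\le\Lambda I$. Representing $B=A-\lambda_0\sum_yy\otimes y$, we obtain $A=\sum_ya_yy\otimes y$ with $a_y\ge\lambda_0$. Taking traces gives $a_y\le\Lambda_0$.

Let $q(\xi)$ be the maximum of $\sum_ya_y\xi_y$ over $a\in[\lambda_0,\Lambda_0]^Y$, and write $\xi(M)=(y\cdot My)_{y\in Y}$. Define
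\[
\F(x,r,p,\xi)=\inf_M\big\{F(x,r,p,M)+q(\xi-\xi(M))\big\}.
\]
By (\ref{F1}), $F(x,r,p,M')\le F(x,r,p,M)+q(\xi(M')-\xi(M))$. This proves (\ref{rep1}). Since $q$ is subadditive, $\F$ is finite and
\[
-q(\xi'-\xi)\le\F(x,r,p,\xi)-\F(x,r,p,\xi')\le q(\xi-\xi').
\]
The two outer expressions are the minimum and the maximum of $\sum_ya_y(\xi_y-\xi'_y)$ over the box $[\lambda_0,\Lambda_0]^Y$. The middle expression is therefore a value of this sum. Finally, the infimum inherits (\ref{F2}) and the monotonicity in $r$, which supplies $b$ and $c$ in (\ref{rep2}).
\end{proof}

For (\ref{isaacs}) one may instead decompose each $A^{ij}(x)$ as above and keep the inf-sup form. Only (\ref{rep1}) and (\ref{rep2}) are used in the paper.

\subsection{A Discrete Harnack Inequality}

We use the following theorem of Kuo and Trudinger \cite{kt90} and Lawler \cite{lawler}. Let $Y\subset\Z^d\setminus\{0\}$ be finite and contain $e_1,\dots,e_d$. On $\eps\Z^d$, let
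\[
Lv(x)=\eps^{-2}\sum_{y\in Y}a_y(x)\big(v(x+\eps y)-2v(x)+v(x-\eps y)\big),\qquad\lambda_0\le a_y(x)\le\Lambda_0.
\]
There is a constant $C$, depending only on $d,Y,\lambda_0,\Lambda_0$, with the following property. If $h/\eps\ge C$, $v\ge0$ at the lattice points of $B(x_1,4h)$, and $Lv=0$ at those of $B(x_1,3h)$, then $\max v\le C\min v$ over the lattice points of $\bar B(x_1,h)$.

\begin{proof}[Proof of Lemma \ref{l:harnack}]
At the nodes of $B(x_1,3h)$ we have $\eps_\pm=\eps$, so $L$ has the form above. Let $f=\|Lv\|_{X\cap B(x_1,3h)}$. Let $v_1$ solve $Lv_1=Lv$ at these nodes and vanish at all other lattice points. The function $(16h^2-|x-x_1|^2)/(2d\lambda_0)$ is nonnegative on $B(x_1,4h)$, and its image under $L$ is at most $-1$. The discrete maximum principle for $L$ shows that $v_1$ exists and that $|v_1|\le C'h^2f$, with $C'=8/(d\lambda_0)$. Now apply the quoted theorem to $v-v_1+C'h^2f$.
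\end{proof}

\subsection{Barrier Functions}

The functions $w_{z,t}$ are variants of Miller's cone barriers \cite{miller}.

\begin{proof}[Proof of Lemma \ref{l:barrier}]
For an admissible operator put $A=\sum_ya_yy\otimes y$, so that $\lambda_0I\le A\le CI$. By (\ref{cons2}), at each $x\in X_0$ and with $D=\bar B(x,h)$,
\begin{equation}\label{smooth}
\big|\LL\varphi-(A:\nabla^2\varphi+b\cdot\nabla\varphi-c\varphi)\big|\le C\big(\eps\|\nabla^3\varphi\|_D+h\|\nabla^2\varphi\|_D\big).
\end{equation}
Choose $a_-,a_+$ with $a_-\le e_1\cdot x\le a_+$ on $\bar\Omega$, and choose $\mu>0$ with $\lambda_0\mu^2-\Lambda\mu\ge2$. By (\ref{smooth}), the function $\psi=e^{\mu(a_+-a_-)}-e^{\mu(e_1\cdot x-a_-)}$ satisfies (\ref{psi}) for small $h$.

Since $\Omega$ is Lipschitz, there are $R_0\in(0,1]$ and $\tau\in(0,1)$ with the following property. For each $z\in\partial\Omega$ there is a unit vector $\nu$ such that the cone
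\[
\mathcal K_z=\{x:(x-z)\cdot\nu>\tau|x-z|\}
\]
does not meet $\bar\Omega\cap B(z,2R_0)$. Let $\zeta(x)=x\cdot\nu/|x|$. For $n>0$,
\[
A:\nabla^2e^{n\zeta}=ne^{n\zeta}\big(n\nabla\zeta\cdot A\nabla\zeta+A:\nabla^2\zeta\big).
\]
On the unit sphere, $|\nabla\zeta|^2=1-\zeta^2$. At $x=-\nu$ we have $\nabla^2\zeta=I-\nu\otimes\nu$. Hence $A:\nabla^2\zeta\ge\lambda_0/2$ on a fixed spherical cap around $-\nu$. On the rest of $\{|x|=1,\ \zeta\le\tau\}$, the quantity $|\nabla\zeta|$ is bounded below. For a large universal $n$, the expression $A:\nabla^2e^{n\zeta}$ is therefore bounded below by a positive universal constant on this whole set. The same is true of $A:\nabla^2w$ for $w=|x|^{-\alpha}e^{n\zeta}$, if $\alpha>0$ is small. By homogeneity, there is a universal $c_2>0$ with
\begin{equation}\label{cone}
A:\nabla^2w(x)\ge c_2|x|^{-\alpha-2}\qquad\text{whenever }\zeta(x)\le\tau.
\end{equation}

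Put $N=4(1-\tau^2)^{-1/2}$, $t_0=R_0/(4N)$, and $z_t=z+Nt\nu$. The ball $B(z_t,4t)$ lies in $\mathcal K_z\cap B(z,2R_0)$. Thus,for $x\in\bar\Omega$, we have $|x-z_t|\ge4t$, and $|x-z_t|$ is comparable to $|x-z|+t$. Since $\mathcal K_z+Nt\nu\subset\mathcal K_z$, we also have $\zeta(x-z_t)\le\tau$ on $\bar\Omega\cap B(z,R_0)$.

Let $0\le\chi\le1$ be smooth, equal to one on $\bar B(0,R_0/2)$, and supported in $B(0,R_0)$. Define
\[
w_{z,t}(x)=t^\alpha\chi(x-z)\,w(x-z_t).
\]
Then (\ref{wup}) and (\ref{wlow}) hold. For $h\le t$, $x\in X_0$ and $j\le3$,
\[
\|\nabla^jw_{z,t}\|_{\bar B(x,h)}\le C(|x-z|+t)^{2-j}\omega_{z,t}(x).
\]
With (\ref{smooth}), this proves the upper bound in (\ref{Lw}).

For the lower bound, use (\ref{cone}) where $|x-z|\le R_0/2$, and use $\omega_{z,t}\le C$ elsewhere. This gives $A:\nabla^2w_{z,t}\ge c_3\omega_{z,t}-C$ on $X_0$, with a universal $c_3>0$. By (\ref{smooth}),
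\[
\LL w_{z,t}\ge\big(c_3-C\theta-C(|x-z|+t)\big)\omega_{z,t}-C.
\]
Take $\theta_0$ so small that $C\theta\le c_3/4$. Where $C(|x-z|+t)\le c_3/4$, the right side is at least $\frac{c_3}2\omega_{z,t}-C$. At the remaining nodes, $\omega_{z,t}$ and $|x-z|+t$ are bounded by universal constants. The lower bound in (\ref{Lw}) follows after enlarging $C_1$.
\end{proof}

\end{document}
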